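\documentclass[12pt,onecolumn,journal]{IEEEtran}

\usepackage{amsmath,amssymb,cite}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Gc}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Cooperative jamming for secret sharing:\\ a counterexample to the duality conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks whether an access structure and its dual have the same information ratio under perfect secret sharing, and shows that they need not. We construct a perfect scheme in which a pool of jammers holds jointly designed randomness that carries no secret. Outer bounds then show that any scheme of nearly the same ratio must reproduce the entropies of this randomness on every subset. A suitable five-variable source gives, for each $k\geq 2\cdot10^6$, an access structure whose information ratio is at most $k+160$, while that of its dual is at least $1.0001k$. The equality was previously known to fail only for schemes that tolerate errors and leakage. It also fails for the average information ratio.
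\end{abstract}

\section{Introduction}
\label{sec:intro}

For linear secret sharing schemes, duality is well understood. A linear scheme for an access structure yields one for the dual structure with no larger shares~\cite{JM}. The lower bound obtained from Shannon's inequalities is also the same for the two structures~\cite{MP}. Whether the information ratio itself is invariant under duality is a long-standing question (see~\cite{CsDual}), and the affirmative answer is known as the duality conjecture~\cite{Bogdanov}. Two results come close to refuting it. Kaced~\cite{Kaced} showed that the dual of an entropy function can violate a non-Shannon inequality. Csirmaz~\cite{CsDual} used this to find an access structure on $174$ participants for which duality fails among \emph{almost perfect} schemes, where small errors and small leakage are allowed. That construction passes through limits of entropy functions and does not supply a perfect scheme. Imperfect linear schemes can be made perfect at no cost in ratio~\cite{JK}, but no such conversion is known for general schemes. To our knowledge, the conjecture has therefore remained open in its original, perfect form.

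We disprove it. Our approach resembles the cooperative encoding of Koyluoglu and El~Gamal~\cite{KE}. In their interference channel, the users choose their randomization together, so that each adds only what is needed, subject to one constraint for every subset of signals. Part of that randomness is decoded by a legitimate receiver, even when it carries no message, and part is left undecodable. Our scheme also has two kinds of randomness.

$1$) Participants called jammers hold samples of a single nonlinear source. A coalition that contains the right jammer \emph{decodes} this randomness and cancels it.

$2$) Short pads, which the relevant coalitions \emph{cannot decode}, hide the secret from every coalition whose knowledge of the source would otherwise leak it in part.

The first ingredient makes the shares small. The second makes the secrecy exact, and it adds only a constant number of symbols to shares of length $k$. We then show that the access structure forces the amount of randomness in every subset of the source. For the dual structure, these forced values are not entropic.

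Several of our tools are borrowed. The lower bounds use Csirmaz's independent sequence argument~\cite{CsSize} and the dual polymatroid of~\cite{MP}. Forcing an entropy function by one-time pads and one auxiliary variable per subset is an idea of Chan and Grant~\cite{CG}, who used it for network codes. The pads are combined as in~\cite{BL}, and the source is a variant of the examples in~\cite{Kaced,CsDual}. What is new is an access structure that forces a given nonlinear entropy function and also has a perfect scheme meeting the resulting bound to first order.

Section~\ref{sec:II} gives the construction and the bounds for a general source. Section~\ref{sec:III} chooses the source and derives the counterexamples, and Section~\ref{sec:IV} lists what is left open. The longer proofs are in the appendices.

\section{Secret Sharing with Cooperative Jammers}
\label{sec:II}

\subsection{System Model and Notations}

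We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. A \emph{polymatroid} is a monotone submodular set function $f$ with $f(\emptyset)=0$. We put
$$f(A|C)=f(A\cup C)-f(C),\qquad I_f(A;B|C)=f(A|C)-f(A|B\cup C).$$
These quantities are nonnegative and obey the usual chain rules. A polymatroid is \emph{almost entropic} if it is a limit of positive multiples of entropy functions.

An \emph{access structure} $\Gamma$ on a finite set $P$ of participants is a family of subsets of $P$ that is closed under taking supersets, contains $P$, and does not contain $\emptyset$. Its members are the \emph{qualified} coalitions. Its \emph{dual} is
$$\Gamma^\perp=\{Z\subseteq P:\ P\setminus Z\notin\Gamma\}.$$
A \emph{perfect scheme} for $\Gamma$ consists of jointly distributed finite random variables, a secret $W$ with $H(W)>0$ and shares $(V_p)_{p\in P}$, such that

$1$) $H(W|V_Z)=0$ for every $Z\in\Gamma$, and

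$2$) $I(W;V_Z)=0$ for every $Z\notin\Gamma$.

The \emph{information ratio} $\sigma(\Gamma)$ is the infimum of $\max_p H(V_p)/H(W)$ over perfect schemes. The \emph{average information ratio} $\bar\sigma(\Gamma)$ has the average over $p$ in place of the maximum. The duality conjecture states that $\sigma(\Gamma)=\sigma(\Gamma^\perp)$ for every $\Gamma$.

Let $0\notin P$ stand for the secret. A polymatroid $f$ on $P\cup\{0\}$ is \emph{compatible} with $\Gamma$ if $f(0|Z)=0$ for $Z\in\Gamma$ and $f(0|Z)=1$ for all other $Z\subseteq P$. Let $\sigma^*(\Gamma)$ be the infimum of $\max_{p\in P}f(p)$ over compatible almost entropic $f$. This is the ratio of almost perfect schemes. The entropy function of a perfect scheme, divided by $H(W)$, is compatible with $\Gamma$, so $\sigma^*(\Gamma)\leq\sigma(\Gamma)$.

A \emph{jamming source} is a tuple $(X_1,\dots,X_m)$ in which each $X_i$ is uniform on $\ZZ_Q$, with $Q\geq2$, and each subtuple $X_S$ is uniform on its support. Its \emph{profile} is
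$$h(S)=H(X_S)/\log Q,\qquad S\subseteq[m].$$
Thus $1\leq h(S)\leq m$ for $S\neq\emptyset$, and $X_S$ takes exactly $Q^{h(S)}$ values. Given any value of $X_S$, the variable $X_i$ is uniform on exactly $Q^{h(i|S)}$ values.

\subsection{Inner Bound}

Fix a jamming source and an integer $k\geq m$. For nonempty $S\subseteq[m]$ let $k_S=\lfloor k/h(S)\rfloor$, so that $1\leq k_S\leq k$ and $k_{\{i\}}=k$. Put
$$L=k^3\prod_{S\neq\emptyset}k_S,\qquad \Omega=[k]\times[L],\qquad N=|\Omega|\geq k^4 .$$
A \emph{cell} $\omega=(t,u)\in\Omega$ lies in row $t$ and column $u$. Its \emph{color} is $\gamma(\omega)=(t,\,u\bmod k)$, so there are $k^2$ colors.

For each nonempty $S$, cut every row into segments of $k_S$ consecutive cells. The set $\Jc_S$ of \emph{jammers} has one participant for each such segment. We abbreviate
$$\Jc_i=\Jc_{\{i\}},\qquad \Gc_S=\bigcup_{i\in S}\Jc_i .$$
For each $i\in[m]$, the set $\Tc_i$ of \emph{transmitters} has one participant for each column.

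There is one \emph{test} $\tau=(i,S)$ for each $i\in[m]$ and $S\subseteq[m]$. It has a set $A_\tau$ of jammers, a set $B_\tau$ of transmitters, a \emph{context} $C_\tau$, a set $\Omega_\tau$ of \emph{active} cells, and a map $\beta_\tau:\Omega_\tau\to B_\tau$.
\begin{itemize}
\item \emph{Type I ($i\in S$).} Here $A_\tau=\Jc_S$, $B_\tau=\Tc_i$ and $C_\tau=\emptyset$. All cells are active, and $\beta_\tau(\omega)$ is the transmitter of the column of $\omega$.
\item \emph{Type II ($i\notin S$).} Here $A_\tau=\Jc_i$ and $C_\tau=\Gc_S$. The first $\kappa_\tau=\lfloor k\,h(i|S)\rfloor$ cells in the segment of each jammer of $\Jc_i$ are active. The set $B_\tau$ consists of new transmitters $\beta_\tau(\omega)$, one for each active cell.
\end{itemize}
In both types, $\alpha_\tau(\omega)\in A_\tau$ denotes the jammer whose segment contains $\omega$. Each test also has its own set $E_\tau$ of $k^2$ \emph{selectors} $e_{\tau,c}$, one for each color $c$. The \emph{scope} of $\tau$ is the disjoint union $P_\tau=A_\tau\cup B_\tau\cup C_\tau\cup E_\tau$.

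Let $P$ be the set of all jammers, transmitters and selectors. A coalition $Z$ belongs to $\Gamma_k$ if, for some test $\tau$, one of the following holds.
\begin{itemize}
\item[(a)] $Z$ contains a selector of $\tau$ and a participant outside $P_\tau$.
\item[(b)] $Z$ contains $C_\tau$ and, for some $\omega\in\Omega_\tau$, the three participants $\alpha_\tau(\omega)$, $\beta_\tau(\omega)$ and $e_{\tau,\gamma(\omega)}$.
\end{itemize}

\begin{theorem}\label{thm:inner}
The access structure $\Gamma_k$ has a perfect scheme in which the secret is uniform on $\ZZ_Q$ and every share takes at most $Q^{k+m2^m}$ values. Hence
$$\sigma(\Gamma_k)\leq k+m2^m .$$
\end{theorem}

\begin{IEEEproof}
We describe the scheme and verify decoding and share sizes. Secrecy is proved in Appendix~\ref{app:secrecy}.

\textbf{Randomness Generation:}
Independently of the secret $W$, the dealer draws an independent copy $(X_1^\omega,\dots,X_m^\omega)$ of the source for every cell $\omega$. The dealer also draws the following independent uniform symbols of $\ZZ_Q$.
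\begin{itemize}
\item A mask $\mu_{i,c}$ for each $i\in[m]$ and each color $c$.
\item For each type II test $\tau$, a mask $\mu_{\tau,c}$ for each color $c$ and a key $K_{\tau,\omega}$ for each active cell $\omega$.
\item For each test $\tau$, a pad $\rho_\tau$, and a pad $\nu_{\tau,p}$ for each $p\in C_\tau$.
\end{itemize}
For a type I test $\tau=(i,S)$ we write $\mu_{\tau,c}=\mu_{i,c}$ and $K_{\tau,\omega}=X_i^\omega$.

Now consider a type II test $\tau=(i,S)$ and a jammer $y\in\Jc_i$. Given the values of $X_S$ on the $k$ cells of $y$, the values of $X_i$ on these cells are uniform on a set of size $D_\tau=Q^{k\,h(i|S)}$. Fix an enumeration of each such set, and let $\Xi_{\tau,y}\in\ZZ_{D_\tau}$ be the index of the actual values. Read the $\kappa_\tau$ keys in the segment of $y$ as the base-$Q$ digits of an integer $K_{\tau,y}<Q^{\kappa_\tau}\leq D_\tau$. The \emph{hint} of $y$ is
$$\Xi_{\tau,y}+K_{\tau,y}\pmod{D_\tau}.$$

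\textbf{Encoding:}
Sums below are in $\ZZ_Q$.
\begin{itemize}
\item A jammer in $\Jc_S$ receives $X_S^\omega$ for every cell $\omega$ of its segment.
\item A transmitter in $\Tc_i$ receives $X_i^\omega+\mu_{i,\gamma(\omega)}$ for every cell $\omega$ of its column.
\item In a type II test, $\beta_\tau(\omega)$ receives $K_{\tau,\omega}+\mu_{\tau,\gamma(\omega)}$ and the hint of $\alpha_\tau(\omega)$.
\item The selector $e_{\tau,c}$ receives the two symbols
\begin{equation}\label{eq:selector}
W+\rho_\tau\qquad\text{and}\qquad W+\mu_{\tau,c}+\sum_{p\in C_\tau}\nu_{\tau,p}.
\end{equation}
\item For each test $\tau$, every participant outside $P_\tau$ receives $\rho_\tau$, and every $p\in C_\tau$ receives $\nu_{\tau,p}$.
\end{itemize}
So in either type of test, $\beta_\tau(\omega)$ holds the \emph{ciphertext} $K_{\tau,\omega}+\mu_{\tau,\gamma(\omega)}$.

The first item takes at most $Q^{k_Sh(S)}\leq Q^k$ values. The second item and each hint also take at most $Q^k$ values. The last item adds at most one symbol per test, and it adds nothing for the test that owns a given selector or type II transmitter. There are $m2^m$ tests, which gives the stated bound.

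\textbf{Decoding:}
Under (a), the coalition holds $W+\rho_\tau$ and $\rho_\tau$. Under (b), it first finds $K_{\tau,\omega}$. In type I, this key is part of the share of $\alpha_\tau(\omega)$. In type II, the jammer $y=\alpha_\tau(\omega)$ and the context together determine $\Xi_{\tau,y}$, and the hint then gives the key. The ciphertext now reveals $\mu_{\tau,\gamma(\omega)}$. The context supplies all the pads $\nu_{\tau,p}$, so~\eqref{eq:selector} gives $W$.
\end{IEEEproof}

A few comments explain the design.
\begin{enumerate}
\item The jammers play the part of the message-free signals of~\cite{KE}. One set of ciphertexts, held by $\Tc_i$, serves all the groups $\Jc_S$ with $i\in S$. A jammer in $\Jc_S$ spends only $h(S)$ symbols per cell to serve $|S|$ groups of transmitters. This saving comes from the joint design of the randomness.
\item Most coalitions know the source only in part, and in a nonlinear way. Rule (a) and the pads $\nu_{\tau,p}$ make each such coalition either fully qualified or fully ignorant. Their cost does not grow with $k$, because they act on the secret and not on the individual cells.
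\item A test has $k^2$ selectors, while the array has at least $k^4$ cells. The selectors are thus too few to replace the jammers, even if they are given shares of length $2k$.
\end{enumerate}

\subsection{Outer Bounds}

The first bound shows that the profile of the source is forced. It holds for every compatible polymatroid, entropic or not, and this is what allows us to apply it to the dual structure.

\begin{theorem}\label{thm:outer}
Let $0\leq\epsilon\leq1$, and let $f$ be a polymatroid compatible with $\Gamma_k$ such that $f(p)\leq(1+\epsilon)k$ for all $p\in P$. Then, for every nonempty $S\subseteq[m]$,
\begin{equation}\label{eq:pin}
-\frac{4m}{k}\ \leq\ \frac{f(\Gc_S)}{N}-h(S)\ \leq\ 3m\epsilon+\frac{10m^2}{k}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:outer}.
\end{IEEEproof}

For a polymatroid $g$ on $[5]$, define
\begin{align}
\Delta(g)={}&I_g(3;4|1,2,5)-I_g(3;4|1,5)-I_g(3;4|2,5)-I_g(1;2|3,4,5)\nonumber\\
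&-I_g(3;4|1,2)-I_g(3;5|1,2)-I_g(4;5|1,2).\label{eq:Delta}
\end{align}

\begin{theorem}\label{thm:dual}
Let $m=5$ and $0\leq\epsilon\leq1$. If $\sigma^*(\Gamma_k^\perp)<(1+\epsilon)k$, then
$$\Delta(h)\leq 210\,\epsilon+\frac{3780}{k}.$$
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:dual}.
\end{IEEEproof}

\section{The Duality Gap}
\label{sec:III}

\subsection{Choice of the Source and Numerical Results}

It remains to find a jamming source with $\Delta(h)>0$. Let $U_1,U_2,U_3$ be independent uniform bits, and let $*$ be an erasure symbol. Define
\begin{gather}
Y_1=\begin{cases}U_3,&U_1=U_2=1,\\ *,&\text{otherwise},\end{cases}\qquad
Y_2=\begin{cases}U_3,&U_1=U_2=0,\\ *,&\text{otherwise},\end{cases}\nonumber\\
Y_3=U_1\oplus U_3,\qquad Y_4=U_2,\qquad Y_5=U_3 .\label{eq:Y}
\end{gather}
Given $Y_5$, this is the familiar AND/OR violation of Ingleton's inequality. The role of $U_3$ is to make the last three terms of~\eqref{eq:Delta} vanish. The entropy function of $(Y_1,\dots,Y_5)$ has
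$$\Delta=\tfrac52-\tfrac32\log3=0.1225\ldots,$$
and passing to type classes gives the following.

\begin{lemma}\label{lem:source}
There is a jamming source with $m=5$ whose profile satisfies $\Delta(h)\geq0.04$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:source}.
\end{IEEEproof}

From here on, $\Gamma_k$ is built from this source. We can now state the main result.

\begin{theorem}\label{thm:main}
For every integer $k\geq2\cdot10^6$,
$$\sigma(\Gamma_k)\ \leq\ k+160\ <\ 1.0001\,k\ \leq\ \sigma^*(\Gamma_k^\perp)\ \leq\ \sigma(\Gamma_k^\perp).$$
In particular, the duality conjecture is false for perfect secret sharing.
\end{theorem}
\begin{IEEEproof}
The first inequality is Theorem~\ref{thm:inner} with $m=5$. If the third failed, Theorem~\ref{thm:dual} with $\epsilon=10^{-4}$ would give $0.04\leq0.021+0.0019$, which is false.
\end{IEEEproof}

The difference $\sigma(\Gamma_k^\perp)-\sigma(\Gamma_k)$ is therefore unbounded. The scheme for $\Gamma_k$ is perfect and uses one fixed secret alphabet. The lower bound for $\Gamma_k^\perp$ holds for secrets of any length, and even for almost perfect schemes. Theorem~\ref{thm:inner} bounds the alphabet of each share, so the result also holds when the ratio is defined through alphabet sizes.

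\subsection{Special Cases}

\subsubsection{The Average Information Ratio}
Repeating participants turns the gap in the largest share into a gap in the average share.

\begin{corollary}\label{cor:avg}
For every $k\geq2\cdot10^6$ there is an access structure $\Lambda$ with
$$\bar\sigma(\Lambda^\perp)\leq\sigma(\Lambda^\perp)\leq k+160<1.00009\,k\leq\bar\sigma(\Lambda).$$
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:avg}.
\end{IEEEproof}

\subsubsection{Linear Schemes}
A linear scheme for $\Gamma_k$, over any finite field and with a secret of any dimension, gives a linear scheme for $\Gamma_k^\perp$ with no larger ratio~\cite{JM,MP}. By Theorem~\ref{thm:main}, every such scheme has ratio at least $1.0001k$. The nonlinearity of the jamming source is thus essential to Theorem~\ref{thm:inner}.

\section{Conclusions}
\label{sec:IV}

We showed that neither the information ratio nor the average information ratio of perfect secret sharing is invariant under duality. The proof embeds the entropy function of a jamming source in an access structure. Jointly designed, decodable randomness makes the shares small, and a bounded number of undecodable pads makes the secrecy exact.

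The examples are very large, and we have not optimized the factor $1.0001$. We do not know whether $\sigma(\Gamma^\perp)/\sigma(\Gamma)$ can be arbitrarily large. Our method also does not decide whether the dual of an ideal access structure is ideal, or whether $\sigma=\sigma^*$ in general.

\appendices

\section{Proof of Theorem~\ref{thm:inner}}
\label{app:secrecy}

Let $Z\notin\Gamma_k$. We show that the view of $Z$ is independent of $W$. Only selectors hold symbols that involve $W$, so we may assume that $Z$ contains a selector of some test $\tau=(i,S)$. Since (a) fails, $Z\subseteq P_\tau$. In particular, $Z$ contains no selector of another test.

The pads of the other tests therefore enter the view only as themselves. The pad $\rho_\tau$ enters only through $W+\rho_\tau$. These symbols are jointly independent of $W$ and the rest of the view, and we discard them. Let $F$ be the set of colors $c$ with $e_{\tau,c}\in Z$. The only remaining symbols that involve $W$ are
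\begin{equation}\label{eq:remaining}
W+\mu_{\tau,c}+\sum_{p\in C_\tau}\nu_{\tau,p},\qquad c\in F .
\end{equation}

\textbf{Incomplete Context:}
Suppose that some $p\in C_\tau$ is not in $Z$. Then $W$ and $\nu_{\tau,p}$ enter the view only through their sum. This sum is uniform and independent of $W$ and all the other randomness, so the view is independent of $W$.

\textbf{Complete Context:}
Now suppose that $C_\tau\subseteq Z$. Call an active cell $\omega$ \emph{hidden} if $\alpha_\tau(\omega)\notin Z$. Let $\Theta$ consist of
\begin{itemize}
\item $W$, all masks, and the pads $\nu_{\tau,p}$;
\item the source symbols held by the jammers in $Z$;
\item the keys $K_{\tau,\omega}$ of the active cells that are not hidden;
\item all hints of $\tau$, if $\tau$ has type II.
\end{itemize}
We claim that the keys of the hidden cells are independent, uniform, and independent of $\Theta$.

In type I, these keys are the symbols $X_i^\omega$ of the hidden cells. Every jammer in $Z$ belongs to $A_\tau$, so $\Theta$ depends on the source only through cells that are not hidden. The claim follows because different cells are independent.

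In type II, the keys were drawn independently of everything in $\Theta$ except the hints. Condition on $X_S^\omega$ for all cells, and on $X_i^\omega$ for the cells of the jammers in $A_\tau\cap Z$. This fixes all source symbols held by jammers in $Z$. The hints of the jammers in $A_\tau\cap Z$ then depend only on keys of cells that are not hidden. For $y\in A_\tau\setminus Z$, the indices $\Xi_{\tau,y}$ are still independent and uniform on $\ZZ_{D_\tau}$. The hints of these jammers are therefore uniform and independent of all keys, masks and pads, and of $W$. This proves the claim.

By the claim, the ciphertexts of the hidden cells are uniform and independent of $\Theta$. The secret and the rest of the view are functions of $\Theta$, so we discard these ciphertexts as well. Every ciphertext left in the view belongs to a cell $\omega$ with both $\alpha_\tau(\omega)$ and $\beta_\tau(\omega)$ in $Z$. Since (b) fails, such a cell has $\gamma(\omega)\notin F$.

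Each mask $\mu_{\tau,c}$ with $c\in F$ now appears only in its own symbol in~\eqref{eq:remaining}. These symbols are thus uniform and independent of $W$ and of the rest of the view. The rest of the view does not involve $W$, which completes the proof.

\section{Proof of Theorem~\ref{thm:outer}}
\label{app:outer}

We use Lemma~\ref{lem:test}, stated and proved at the end of this appendix. It gives
\begin{equation}\label{eq:test}
I_f(A_\tau;B_\tau|C_\tau)\geq|\Omega_\tau|-3N/k
\end{equation}
for every test $\tau$.

\textbf{Lower Bound:}
A type II test $(i,S)$ has $(N/k)\lfloor k\,h(i|S)\rfloor\geq N(h(i|S)-1/k)$ active cells. By~\eqref{eq:test},
$$f(\Jc_i|\Gc_S)\geq N\big(h(i|S)-4/k\big),\qquad i\notin S .$$
Adding the elements of a set one at a time and summing gives the left side of~\eqref{eq:pin}.

\textbf{Upper Bound:}
Put $\eta=\epsilon+3/k$. The sets $\Tc_i$ and $\Jc_i$ each have $N/k$ members, so $f(\Tc_i)$ and $f(\Jc_i)$ are at most $(1+\epsilon)N$. For $i\in S$, apply~\eqref{eq:test} to the type I tests $(i,S)$ and $(i,\{i\})$. This gives
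$$f(\Tc_i|\Jc_S)\leq\eta N,\qquad f(\Jc_i|\Tc_i)\leq\eta N .$$
Hence $f(\Jc_i|\Jc_S)\leq2\eta N$ for each $i\in S$, and
\begin{equation}\label{eq:GS}
f(\Gc_S)\leq f(\Jc_S)+2m\eta N .
\end{equation}
Next, $k<h(S)(k_S+1)$ and $k_S\geq\lfloor k/m\rfloor\geq k/(2m)$. It follows that $k/k_S\leq h(S)+2m^2/k$. Since $\Jc_S$ has $N/k_S$ members,
$$\frac{f(\Jc_S)}{N}\leq(1+\epsilon)\frac{k}{k_S}\leq h(S)+m\epsilon+\frac{4m^2}{k}.$$
Together with~\eqref{eq:GS}, this gives the right side of~\eqref{eq:pin}.

\begin{lemma}\label{lem:test}
If $f$ is compatible with $\Gamma_k$ and $f(p)\leq2k$ for all $p\in P$, then~\eqref{eq:test} holds for every test $\tau$.
\end{lemma}

\begin{IEEEproof}
We drop the subscript $\tau$. Let $A^t$ be the set of jammers of $A$ in row $t$. Let $E^t$ be the set of the $k$ selectors whose color belongs to row $t$. Fix $t$, and put
$$D=C\cup A^1\cup\dots\cup A^{t-1},\qquad G=A^t\cup E^t\cup\{0\}.$$
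List the active cells of row $t$ as $\omega_1,\dots,\omega_n$. The transmitters $b_j=\beta(\omega_j)$ are distinct. Write $B^j=\{b_1,\dots,b_j\}$, and consider
$$Z_j=D\cup B^{j-1}\cup\{\alpha(\omega_j),\,e_{\gamma(\omega_j)}\}.$$

The coalition $Z_j\cup\{b_j\}$ is qualified by (b). We check that $Z_j$ is not. It lies within the scope of $\tau$ and contains a single selector. It could therefore be qualified only through (b), by a cell $\omega$ with $\gamma(\omega)=\gamma(\omega_j)$. Such a cell lies in row $t$, so $\alpha(\omega)\in Z_j$ forces $\alpha(\omega)=\alpha(\omega_j)$. A segment has at most $k$ consecutive cells, so its colors are distinct, and hence $\omega=\omega_j$. But $\beta(\omega_j)=b_j\notin Z_j$.

Compatibility now gives $I_f(b_j;0|Z_j)=1$. We have
$$D\cup B^{j-1}\subseteq Z_j,\qquad Z_j\cup\{0\}\subseteq D\cup B^{j-1}\cup G .$$
By submodularity,
$$I_f(b_j;G|D\cup B^{j-1})\geq f(b_j|Z_j)-f(b_j|Z_j\cup\{0\})=1 .$$
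Summing over $j$ yields $I_f(B;G|D)\geq n$. Since $f(E^t\cup\{0\})\leq2k^2+1\leq3k^2$,
$$I_f(B;A^t|C\cup A^1\cup\dots\cup A^{t-1})\geq n-3k^2 .$$
Summing over the $k$ rows gives $I_f(A;B|C)\geq|\Omega_\tau|-3k^3$. Finally, $k^3\leq N/k$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:dual}}
\label{app:dual}

We use the inequality of Makarychev, Makarychev, Romashchenko and Vereshchagin~\cite{MMRV} (see also~\cite[Example 3]{KR}). For any five finite random variables,
\begin{align}
I(R_3;R_4)\leq{}& I(R_3;R_4|R_2)+I(R_3;R_4|R_1)+I(R_1;R_2)\nonumber\\
&+I(R_3;R_4|R_5)+I(R_3;R_5|R_4)+I(R_4;R_5|R_3).\label{eq:MMRV}
\end{align}
By averaging, it remains true when every term is conditioned on a further variable. By continuity, it then holds in this conditional form for every almost entropic polymatroid.

Let $\varphi$ be an almost entropic polymatroid on $M=P\cup\{0\}$ that is compatible with $\Gamma_k^\perp$ and has $\varphi(p)\leq(1+\epsilon)k$ for all $p\in P$. Its dual is
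$$f(A)=\varphi(M\setminus A)+\sum_{a\in A}\varphi(a)-\varphi(M).$$
This function is submodular and vanishes at $\emptyset$. For $a\notin A$,
\begin{equation}\label{eq:increment}
f(a|A)=\varphi(a)-\varphi\big(a\,\big|\,M\setminus(A\cup\{a\})\big).
\end{equation}
The right side lies between $0$ and $\varphi(a)$. So $f$ is a polymatroid, and $f(p)\leq(1+\epsilon)k$ for all $p\in P$.

Taking $a=0$ in~\eqref{eq:increment} gives $f(0|Z)=1-\varphi(0|P\setminus Z)$. This equals $1$ if $P\setminus Z\in\Gamma_k^\perp$, that is, if $Z\notin\Gamma_k$, and it equals $0$ otherwise. Thus $f$ is compatible with $\Gamma_k$, and Theorem~\ref{thm:outer} applies to it.

Put $g(S)=f(\Gc_S)/N$ for $S\subseteq[5]$. By~\eqref{eq:pin}, $g(S)-h(S)$ lies between $-20/k$ and $15\epsilon+250/k$. Expanding~\eqref{eq:Delta} gives $14$ values of $g$ with a plus sign and $14$ with a minus sign, counted with multiplicity. Therefore
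\begin{equation}\label{eq:close}
\Delta(g)\geq\Delta(h)-14\Big(15\epsilon+\frac{270}{k}\Big).
\end{equation}

For pairwise disjoint sets $A,B,C\subseteq M$, the definition of $f$ gives
$$I_f(A;B|C)=I_\varphi\big(A;B\,\big|\,M\setminus(A\cup B\cup C)\big).$$
Apply this identity to the seven terms of $N\Delta(g)$. In the order of~\eqref{eq:Delta}, they become the seven terms of~\eqref{eq:MMRV} for $\varphi$, with $R_i=\Jc_i$ and with every term conditioned on $M\setminus\Gc_{[5]}$. Hence $\Delta(g)\leq0$, and the theorem follows from~\eqref{eq:close}.

\section{Proof of Lemma~\ref{lem:source}}
\label{app:source}

We first evaluate~\eqref{eq:Delta} for the variables~\eqref{eq:Y}. Given $Y_5$, the variables $Y_1,Y_2,Y_3,Y_4$ are equivalent to $U_1\wedge U_2$, $U_1\vee U_2$, $U_1$ and $U_2$, respectively. Hence
$$I(Y_3;Y_4|Y_1,Y_2,Y_5)=\tfrac12,\qquad I(Y_1;Y_2|Y_3,Y_4,Y_5)=0 .$$
Two bits that are uniform on three of their four joint values have mutual information $\log3-\frac43$. So
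$$I(Y_3;Y_4|Y_1,Y_5)=I(Y_3;Y_4|Y_2,Y_5)=\tfrac34\big(\log3-\tfrac43\big).$$
If $(Y_1,Y_2)\neq(*,*)$, then this pair determines $U_1,U_2,U_3$. If $(Y_1,Y_2)=(*,*)$, then $U_2=1\oplus U_1$ and $(U_1,U_3)$ is uniform, so $Y_3,Y_4,Y_5$ are pairwise independent. The last three terms of~\eqref{eq:Delta} therefore vanish, and the total is $v=\frac52-\frac32\log3$.

We now pass to type classes, as in~\cite{CY}. Let $n$ be a multiple of $8$. Draw uniformly a sequence of $n$ triples $(U_1,U_2,U_3)$ in which all eight triples occur equally often, and let $Q$ be the number of such sequences. Let $\tilde X_i$ be the resulting sequence of values of $Y_i$.

Permutations of the $n$ positions act transitively on these sequences and commute with each map $\tilde X_S$. So $\tilde X_S$ is uniform on a type class, whose size $Q_S$ divides $Q$. The standard estimate for type classes gives
$$\log Q_S=nH(Y_S)+O(\log n),\qquad \log Q=3n+O(\log n).$$

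Let $X_i$ be the pair formed by $\tilde X_i$ and an independent uniform variable with $Q/Q_{\{i\}}$ values. Then $X_i$ is uniform on $Q$ values, which we identify with $\ZZ_Q$, and every $X_S$ is uniform on its support. So $(X_1,\dots,X_5)$ is a jamming source. The added variables are independent of each other and of the $\tilde X_i$, so they change no term of~\eqref{eq:Delta}. Consequently
$$\Delta(h)=\frac{nv+O(\log n)}{3n+O(\log n)}\ \longrightarrow\ \frac v3=0.0408\ldots,$$
and any sufficiently large $n$ proves the lemma.

\section{Proof of Corollary~\ref{cor:avg}}
\label{app:avg}

Let $\mathcal K$ be the closure of the set of vectors $(H(V_p)/H(W))_{p\in P}$ of perfect schemes for $\Gamma_k^\perp$. Running independent copies of two schemes in parallel shows that $\mathcal K$ is convex. By Theorem~\ref{thm:main}, $\mathcal K$ is disjoint from the open convex set $\{x:\ x_p<1.0001k\text{ for all }p\}$. A separating hyperplane gives a probability vector $w$ such that
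$$\sum_p w_px_p\geq1.0001k\qquad\text{for all }x\in\mathcal K .$$
Choose positive integers $n_p$, with sum $n$, such that $n_p/n\geq(1-10^{-6})w_p$ for all $p$.

Replace each participant $p$ by $n_p$ clones. A coalition belongs to $\Lambda$ if the set of those $p$ of which it contains \emph{some} clone belongs to $\Gamma_k^\perp$. Given a perfect scheme for $\Lambda$, keep for each $p$ a clone whose share has the least entropy. This leaves a perfect scheme for $\Gamma_k^\perp$, with some vector $x\in\mathcal K$. The average ratio of the given scheme is thus at least
$$\sum_p\frac{n_p}{n}\,x_p\geq(1-10^{-6})\cdot1.0001k\geq1.00009k .$$

A coalition belongs to $\Lambda^\perp$ exactly when the set of those $p$ of which it contains \emph{every} clone belongs to $\Gamma_k$. Take the scheme of Theorem~\ref{thm:inner} and regard each share as an element of a cyclic group of order $Q^{k+160}$. Split the share of $p$ into $n_p$ uniformly random summands, one for each clone. A coalition that misses a clone of $p$ sees only independent uniform summands from $p$. This is a perfect scheme for $\Lambda^\perp$ with ratio at most $k+160$.

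\end{document}
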